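# Endomorphisms of simply connected projective manifolds split as products

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every surjective endomorphism of a simply connected smooth complex projective variety is the product of an automorphism and of endomorphisms of rationally connected varieties, each of which has a polarized iterate. No positivity is assumed of the map or of the variety. This answers the splitting question of Meng and Zhong, and extends both of their rigidity theorems beyond int-amplified maps and rationally connected varieties.

## 1. Introduction

We work over $\mathbb C$. An *endomorphism* is a surjective morphism from a projective variety to itself. It is *$q$-polarized* if $f^*H\sim qH$ for an ample $H$ and an integer $q>1$. It is *int-amplified* if $f^*H-H$ is ample for some ample $H$. Equivalently, all eigenvalues of $f^*$ on $N^1(X)$ have modulus greater than 1 [Me, Theorem 1.1].

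### Previous results

Let $X$ be a smooth rationally connected projective $n$-fold. Meng and Zhong proved the following.

* If $f$ is int-amplified and étale outside a reduced divisor $D=f^{-1}(D)$, then $(X,D)$ is a toric pair [MZ, Theorem 1.5].
* If the eigenvalues of $f^*|_{N^1(X)}$ are $n$ distinct real numbers greater than 1, then $X\cong(\mathbb P^1)^n$ [MZ, Theorem 1.6].

They asked whether $(X,f)$ is a product of $r$ polarized systems whenever the eigenvalues are $r$ distinct integers greater than 1 [MZ, Question 1.8].

Moraga, Yáñez and Yeong extended the first theorem to singular log Calabi–Yau pairs [MYY]. Jiang and Luo proved that $X$ is toric if it has an int-amplified Galois endomorphism [JL]. Both works require an int-amplified map.

Without that hypothesis, structure theorems are known for surfaces [Na1], for Fano threefolds [MZZ], for smooth threefolds [MZa], and for certain Mori fibre spaces [MWY]. For example, a smooth Fano threefold with a non-invertible endomorphism is toric or is the product of $\mathbb P^1$ and a del Pezzo surface [MZZ]. To my knowledge, Question 1.8 has remained open, and no product theorem for arbitrary endomorphisms was known in all dimensions.

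### New results

**Theorem A.** *Let $f$ be an endomorphism of a simply connected smooth projective variety $X$. Then*
$$(X,f)\cong (X_0,f_0)\times(X_1,f_1)\times\dots\times(X_r,f_r),\qquad r\ge 0,$$
*where:*

1. *$f_0$ is an automorphism of $X_0$, which may be a point;*
2. *$X_1,\dots,X_r$ are smooth, rationally connected and of positive dimension;*
3. *there are $m\ge1$ and distinct integers $q_1,\dots,q_r>1$ such that $(f_i^m)^*=q_i\cdot\mathrm{id}$ on $\operatorname{Pic}(X_i)$. In particular, $f_i^m$ is $q_i$-polarized.*

By [Yo, Corollary 1.4], the varieties $X_1,\dots,X_r$ are of Fano type.

**Corollary B.** *Let $X,f$ be as in Theorem A, and let $n=\dim X$.*

1. *If the distinct eigenvalues of $f^*|_{N^1(X)}$ are real numbers $\lambda_1,\dots,\lambda_r>1$, then $(X,f)=\prod_{i=1}^r(X_i,f_i)$ with $f_i$ being $\lambda_i$-polarized. So [MZ, Question 1.8] has a positive answer.*
2. *Let $r$ be the number of distinct moduli of those eigenvalues that are not algebraic units. Then $r\le n$. If $r=n$, then $X\cong(\mathbb P^1)^n$. If $r=n-1\ge1$, then $X\cong(\mathbb P^1)^{n-2}\times S$ for a toric surface $S$.*
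3. *If $f$ is étale outside a reduced divisor $D=f^{-1}(D)$, then $X=X_0\times T$ and $D=D_0\times T+X_0\times\partial T$. Here $(T,\partial T)$ is a toric pair and $f_0$ preserves $D_0$.*
4. *If $f$ is Galois, then $X=X_0\times T$ with $T$ toric.*
5. *If $X,f$ are defined over $\overline{\mathbb Q}$, the Kawaguchi–Silverman conjecture for the automorphism $f_0$ implies the conjecture for $f$.*

Both hypotheses of Theorem A are needed.

* The map $(x,y)\mapsto(x^3,y^5)$ descends to the singular surface $(\mathbb P^1\times\mathbb P^1)/((x,y)\sim(-x,-y))$. Its eigenvalues are 3 and 5, and the surface is not a product.
* For a non-torsion line bundle $M$ of degree zero on an elliptic curve, multiplication by 2 lifts to $\mathbb P(\mathcal O\oplus M)$ with eigenvalues 2 and 4. This surface is not a product either.

We do not prove Fakhruddin's conjecture that the polarized factors are toric. Theorem A reduces its int-amplified version [MZ, Question 1.2] to the polarized one.

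### Method and conventions

Section 2 constructs a smooth fibration $X\to Y$ over an étale endomorphism. Section 3 shows that the ramification divisor $R_f$ satisfies $(f^*)^{-k}R_f\to0$. Section 4 uses this to construct a flat connection on $X\to Y$, which splits off $f_0$. Section 5 separates the polarized factors.

The fields $K_{\mathcal S}$ of Section 3 are a variant of the dynamical Iitaka fibration of [MZa]. The idea of trivializing an invariant logarithmic sheaf comes from [HN] and [MZ].

An endomorphism $f$ is finite, and it is flat if $X$ is smooth. The map $f^*$ is an automorphism of $N^1(X)$ and of the nef cone. Smooth projective rationally connected varieties are simply connected. On a simply connected smooth projective variety, numerical and linear equivalence of divisors agree. The letter $c$ denotes positive constants independent of the iteration index $k$.

## 2. A smooth fibration over an étale endomorphism

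In this section $X$ is any smooth projective $n$-fold with an endomorphism $f$. Fix a very ample $H$, and let $H_k=(f^*)^{-k}H$, an ample rational class.

A *tree* is a morphism to $X$ from a connected nodal projective curve of arithmetic genus zero. Spaces of stable maps are proper. Hence the pairs of points joined by a tree of $H_k$-degree at most $\varepsilon$ form a closed subset of $X\times X$.

**Lemma 2.1.** *Let $\mathcal Q$ be a coherent sheaf with $f^*\mathcal Q\cong\mathcal Q$. There is $\varepsilon>0$ such that $b^*\mathcal Q$ is a trivial vector bundle whenever $b:\mathbb P^1\to X$ satisfies $\deg b^*H_k\le\varepsilon$ for some $k\ge0$.*

*Proof.* Choose a presentation $\mathcal O(-a'H)^s\to\mathcal O(-aH)^t\to\mathcal Q\to0$ with $a,a'>0$. Let $b':B\to X$ be a map from a smooth projective curve. Every line bundle quotient of $b'^*\mathcal Q$ has degree at least $-a\deg b'^*H$. Also $\deg b'^*\mathcal Q\le ta'\deg b'^*H$, where the degree includes the length of the torsion.

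Given $b$, choose a finite cover $\varphi:B\to\mathbb P^1$ and a map $b'$ with $f^kb'=b\varphi$. Then $b'^*\mathcal Q\cong\varphi^*b^*\mathcal Q$ and $\deg b'^*H\le\varepsilon\deg\varphi$. Write $b^*\mathcal Q=\tau\oplus\bigoplus\mathcal O(e_i)$ with $\tau$ torsion. The two bounds give
$$e_i\ge-a\varepsilon,\qquad \operatorname{length}\tau+\sum e_i\le ta'\varepsilon .$$
For small $\varepsilon$, integrality forces $\tau=0$ and all $e_i=0$. ∎

**Proposition 2.2.** *There are a smooth morphism $\pi:X\to Y$ with rationally connected fibres onto a smooth projective variety, and an étale endomorphism $f_Y$ with $\pi f=f_Y\pi$, having the following property. There is a sequence $\varepsilon_k\to0$ such that, for $k\gg0$, any two points of a fibre are joined inside that fibre by a tree of $H_k$-degree at most $\varepsilon_k$.*

*Proof.* **Step 1: an invariant foliation.** The integral curve class $\alpha_k=f^k_*(H^{n-1})$ is a positive multiple of $H_k^{n-1}$. Let $\mu_1(k)\ge\dots\ge\mu_n(k)$ be the Harder–Narasimhan slopes of $T_X$ for $\alpha_k$, repeated according to rank.

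Finite pullback preserves semistability [HL, Lemma 3.2.2]. So the $\alpha_k$-slopes of $f^*T_X$ are the $\mu_i(k+1)$. The injection $df:T_X\to f^*T_X$ therefore gives $\mu_i(k)\le\mu_i(k+1)$. These numbers lie in $\frac1{n!}\mathbb Z$. Hence there is $d$ such that $\mu_i(k)\to\infty$ for $i\le d$, while $\mu_i(k)$ is eventually constant for $i>d$.

For $k\ge k_0\gg0$, let $\mathcal F_k\subset T_X$ be the term of rank $d$ of the filtration, and put $\mathcal N_k=T_X/\mathcal F_k$. Comparing slopes gives $df(\mathcal F_k)\subset f^*\mathcal F_{k+1}$. The induced map $\mathcal N_k\to f^*\mathcal N_{k+1}$ is generically bijective, and both sheaves have the same $\alpha_k$-degree. So it is an isomorphism in codimension one. It follows that
$$\mu_{\max,\alpha_{k+1}}(\mathcal N_k)=\mu_{\max,\alpha_{k_0+1}}(\mathcal N_{k_0})$$
does not depend on $k$. Since $\mu_d(k+1)\to\infty$, the map $\mathcal F_{k+1}\to\mathcal N_k$ vanishes for large $k$. Thus $\mathcal F_k=\mathcal F$ and $\mathcal N_k=\mathcal N$ are eventually independent of $k$. The Lie bracket $\wedge^2\mathcal F\to\mathcal N$ also vanishes by slopes, so $\mathcal F$ is a foliation.

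The sheaves $\mathcal N\subset f^*\mathcal N\subset f^{2*}\mathcal N\subset\cdots$ all embed in $\mathcal N^{**}$, so this chain stabilizes. By faithful flatness,
$$df:\mathcal N\xrightarrow{\ \sim\ }f^*\mathcal N. \tag{1}$$
If $d=0$, take $Y=X$. Assume now that $d>0$.

**Step 2: small trees.** Flenner's restriction theorem [HL, Theorem 7.1.1] gives an integer $a$, depending only on $(X,H)$, such that any $H$-semistable sheaf of rank at most $n$ stays semistable on a general complete intersection curve $C$ of members of $|aH|$.

For each large $k$ take such a general $C$, and put $h=f^k|_C$. The genus $g(C)$ and the number $\deg h^*H_k=H\cdot C$ do not depend on $k$. The curve $h(C)$ lies in the regular locus $X^\circ$ of $\mathcal F$, and $\mu_{\min}(h^*\mathcal F)\ge\mu_d(k)$.

In particular $h^*\mathcal F$ is ample. By the Bogomolov–McQuillan theorem ([BM], [KST, Theorem 1]), the leaf through a general point $x$ is algebraic and its closure $F_x$ is rationally connected. Let $\mathcal R\subset X\times X$ be the closure of the union of these $\{x\}\times F_x$. It is irreducible of dimension $n+d$.

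As in [BM], the local leaves form a smooth analytic branch of $\mathcal R$ along the diagonal of $X^\circ$. So the first projection $\mathcal R^\nu\to X$ from the normalization has a section over $X^\circ$. Along this section it is smooth, with relative tangent bundle $\mathcal F$. Consequently $C\times_X\mathcal R^\nu\to C$ is smooth along a section $\sigma$ with normal bundle $h^*\mathcal F$.

Let $m$ be the largest integer with $\mu_d(k)-2m>2g(C)-2$, and put $\varepsilon_k=(H\cdot C)/m$. Then $\varepsilon_k\to0$. For distinct general points $p_1,\dots,p_{2m}\in C$ we have $H^1(C,h^*\mathcal F(-\sum p_i))=0$. Thus $\sigma$ is unobstructed, and evaluation of its deformations at the $p_i$ is submersive. Projecting to $X$, we obtain deformations of $h$ sending the $p_i$ to prescribed general points of $F_{h(p_i)}$.

We now degenerate these maps, in the manner of Kollár–Miyaoka–Mori. Let $W\subset C\times X$ be the closure of the union of $\{p\}\times F_{h(p)}$ over general $p$. By properness, *any* $2m$ points of $W$ lie on a stable limit of graphs of deformations of $h$. Such a limit consists of one copy of $C$, together with trees mapped into fibres of $C\times X\to C$. Its total $H_k$-degree is $H\cdot C$.

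Apply this to the points $(p_i,h(p_i))$ and $(p_i,x_i)$ for $1\le i\le m$, where the $p_i$ are distinct and general and $x_i\in F_{h(p_i)}$ is general. The tree over $p_i$ joins $h(p_i)$ to $x_i$. One of these $m$ trees has degree at most $\varepsilon_k$. Each pair $(h(p_i),x_i)$ is a general point of $\mathcal R$. By closedness, every pair in $\mathcal R$ is joined by a tree of $H_k$-degree at most $\varepsilon_k$.

**Step 3: the foliation is regular.** By (1), we may take $k$ so large that Lemma 2.1 applies to $\mathcal N$ with $\varepsilon=\varepsilon_k$. Let $x\in X$, and let $V$ be a component of the fibre of $\mathcal R$ over $x$. Then $\dim V\ge d$.

By Step 2, there are a smooth variety $S$ and families $u_1,\dots,u_s:\mathbb P^1\times S\to X$ of curves of $H_k$-degree at most $\varepsilon_k$ such that
$$u_1(0,\cdot)=x,\qquad u_i(\infty,\cdot)=u_{i+1}(0,\cdot),\qquad u_s(\infty,\cdot):S\to V\text{ is dominant}.$$
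For $t\in S$ and $v\in T_tS$, the derivative $\partial_vu_i$ gives a section of the trivial bundle $u_i(\cdot,t)^*\mathcal N$. The first section vanishes at $0$, hence identically. By induction on $i$, all of them vanish.

So at a general $x'\in V$, the surjection $T_{x'}X\to\mathcal N\otimes\mathbb C(x')$ kills $T_{x'}V$. The dimension of the fibres of $\mathcal N$ is constant along the chain, so
$$\dim\mathcal N\otimes\mathbb C(x)=\dim\mathcal N\otimes\mathbb C(x')\le n-d .$$
Hence $\mathcal N$ is locally free and $\mathcal F$ is regular. Its general leaf is then compact and rationally connected.

A regular foliation on a projective manifold with such a leaf is the relative tangent bundle of a submersion $\pi:X\to Y$ with rationally connected fibres [Hö, Section 2]. The manifold $Y$ is projective because it maps finitely to the Hilbert scheme of $X$. The map $f$ descends to $f_Y$, which is étale by (1). Finally, a map $b:\mathbb P^1\to X$ with $b^*\pi^*T_Y$ trivial has $d(\pi b)=0$. So our trees lie in fibres. ∎

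**Corollary 2.3.**

1. *If $\mathcal Q$ is coherent and $f^*\mathcal Q\cong\mathcal Q$, then $\mathcal Q|_F$ is a trivial vector bundle for every fibre $F$ of $\pi$.*
2. *The numerical class of a curve in a fibre is never periodic under $f_*$.*

*Proof.* We first show that a vector bundle $\mathcal V$ on $F$ is trivial if, for some large $k$, it is trivial on all rational curves of $H_k$-degree at most $\varepsilon_k$.

Fix $x\in F$. There is a projective variety $S$ carrying a family of two-pointed trees in $F$ of degree at most $\varepsilon_k$, whose first point maps to $x$ and whose second evaluation $e:S\to F$ is surjective. The pullback of $\mathcal V$ is trivial on each tree, so it descends to $S$. Comparing the two marked sections gives $e^*\mathcal V\cong\mathcal V_x\otimes\mathcal O_S$. Thus $\mathcal V$ and its dual are nef, and $\mathcal V$ is trivial on every rational curve. Such a bundle on a rationally connected manifold is trivial [BdS].

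(1) By Lemma 2.1 and Proposition 2.2, $\mathcal Q|_F$ has constant rank, and the criterion applies.

(2) Otherwise 1 is an eigenvalue of some $f^{m*}$ on $N^1(X/Y)_{\mathbb Q}$. Choose a line bundle $M$ representing an eigenvector, and choose $c$ with $cH\pm M$ ample. If $m$ divides $k$ and $B$ is a curve in a fibre, then
$$|M\cdot B|=|(f^*)^{-k}M\cdot B|\le c\,H_k\cdot B .$$
Once $c\varepsilon_k<1$, the criterion shows that $M$ is trivial on all fibres. This is a contradiction. ∎

## 3. The ramification divisor is expanding

In this section $X$ is a normal projective $n$-fold with finitely generated class group. This condition passes to normal birational models. Let $f$ be an endomorphism of degree $\delta$. Fix a very ample $H$, and write $\deg E=E\cdot H^{n-1}$ for a Weil divisor $E$.

Call a prime divisor $E$ *expanding* if $\delta^{-k}\deg f^k_*E\to0$. For smooth $X$, this means that $(f^*)^{-k}E\to0$ in $N^1(X)$. The condition does not depend on $H$ and can be tested on an iterate. It passes from a strict transform on an equivariant birational model over $X$ down to $X$.

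Call $E$ *totally periodic* if $f^{-m}(E)=E$ for some $m\ge1$. We use three immediate facts.

* **(E1)** $E$ is expanding if and only if $f(E)$ is.
* **(E2)** If $\Delta\sim\Delta'$ are effective and all components of $\Delta$ are expanding, then so are those of $\Delta'$.
* **(E3)** A totally periodic component $E$ of $R_f$ is expanding. Indeed, $f^{m*}E=eE$ with $e>1$, so $f^m_*E=(\delta^m/e)E$.

**Theorem 3.1.** *Every component of $R_f$ is expanding.*

### Invariant subfields

Let $\mathbb C\subset K\subset\mathbb C(X)$ be a subfield. A prime divisor $E$ is *$K$-vertical* if $\operatorname{ord}_E$ is nonzero on $K^*$, and *$K$-horizontal* otherwise. We use the following notation.

* $\Omega_K$ is the saturated subsheaf of $\Omega^1$ generically spanned by $dK$, on the smooth locus.
* $\omega_K$ is the Weil divisor class of $\det\Omega_K$.
* $\mathcal F_K$ is the foliation annihilating $K$.
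* $R_K$ is the $K$-vertical part of $R_f$.

Call $K$ *invariant* if it is algebraically closed in $\mathbb C(X)$ and $f^*K\subset K$. In that case $E$ is $K$-vertical if and only if $f(E)$ is.

An invariant $K$ has a normal projective *model* $Z$ on which $f$ induces an endomorphism $g$. This is the Chow reduction [Na2]. Take $Z$ to be the normalization of the closure, in the Chow variety, of the family of general fibres $X_z$. On the closure of the graph of $g$ we have $f_*[X_z]=e[X_{z'}]$ for a fixed $e$. So this closure is finite and birational over $Z$, and $g$ is a morphism. The map $f$ then lifts to the normalized graph of $X\dashrightarrow Z$.

**Lemma 3.2.**

1. *For any $K$, a prime divisor $E$ is $K$-vertical if and only if $\mathcal F_K$ is tangent to $E$.*
2. *If $K$ is invariant, then $R_K\sim\omega_K-f^*\omega_K$. Moreover $df:\mathcal F_K\to f^*\mathcal F_K$ is an isomorphism at the generic point of every $K$-vertical divisor.*

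*Proof.* (1) Let $t$ be a local equation of $E$. If $u\in K^*$ has $\operatorname{ord}_Eu\ne0$, then $t\,du/u\in\Omega_K$ is a nonzero multiple of $dt$ along $E$. This gives tangency. If $E$ is horizontal, then $K$ embeds in $\mathbb C(E)$. So $\Omega_K|_E\to\Omega_E^1$ is generically injective, and $\mathcal F_K$ is generically transverse to $E$.

(2) At a general point of $E$, the differential $df$ maps $T_E$ isomorphically to $T_{f(E)}$. By (1), it is therefore invertible on $\mathcal F_K$ if $E$ is vertical, and on $T_X/\mathcal F_K$ if $E$ is horizontal. So its determinant on $T_X/\mathcal F_K$ has divisor $R_K$. ∎

Let $K$ be invariant. Let $\mathcal S$ be a set of $K$-vertical prime divisors that is closed under taking components of preimages. Consider the field generated by the $u\in K^*$ whose divisors are supported on $\mathcal S$, and let $K_{\mathcal S}$ be its algebraic closure in $K$. This is again an invariant field.

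**Lemma 3.3.**

1. *The $K_{\mathcal S}$-horizontal members of $\mathcal S$ are finite in number, and their union $D$ satisfies $f^{-1}(D)=D$. In particular they are totally periodic.*
2. *Every $K_{\mathcal S}$-vertical prime divisor is a component of an effective divisor that is linearly equivalent to an effective divisor supported on $\mathcal S$.*

*Proof.* (1) Let $\Lambda$ be the group of $K$-vertical divisors modulo $\operatorname{div}K^*$. The kernel of $\Lambda\to\operatorname{Cl}(X)$ is $\{u:\operatorname{div}u\text{ is vertical}\}/K^*$.

Let $\Gamma\to Z$ be the normalized graph. Taking orders along the finitely many horizontal exceptional divisors of $\Gamma\to X$ embeds this kernel in a lattice. Indeed, a function without zeros or poles on the generic fibre of $\Gamma\to Z$ lies in $K$. So $\Lambda$ is finitely generated.

By the definition of $K_{\mathcal S}$, its horizontal members in $\mathcal S$ are linearly independent in $\Lambda$. They thus form a finite set closed under preimages, and $f^{-1}$ permutes such a set.

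(2) If $E$ is $K_{\mathcal S}$-vertical, some nonzero polynomial $w$ in the generators $u$ has $\operatorname{ord}_Ew\neq0$. The poles of $w$ lie in $\mathcal S$, and $E$ is a zero or a pole of $w$. ∎

### Two positivity lemmas

Call a product of $j$ nef classes *nonzero* if its intersection with $B^{n-j}$ is positive for one, equivalently every, nef and big class $B$.

**Lemma 3.4.** *Let $D_1,\dots,D_r$ be nef eigenvectors of $f^*$ with distinct eigenvalues. If each $D_i^{a_i}$ is nonzero, then $\sum a_i\le n$ and $\prod D_i^{a_i}$ is nonzero.*

*Proof.* We use the following consequence of the Hodge index theorem ([DS, Lemme 4.4], [MZ, Proposition 4.4]). Let $\Pi$ be a product of at most $n-2$ nef classes, and let $D,D'$ be nef. If $\Pi D$ and $\Pi D'$ are nonzero eigenvectors with different eigenvalues, then $\Pi DD'$ is nonzero.

Induct on $\sum a_i$. We may assume that $a_i,a_j>0$ for two indices $i\ne j$. Write the product as $\Pi D_iD_j$. By induction $\Pi D_i$ and $\Pi D_j$ are nonzero, and their eigenvalues differ. They cannot have codimension $n$, where the only eigenvalue is $\delta$. Now apply the quoted result. ∎

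**Lemma 3.5.** *Let $K'\subsetneq K$ be invariant fields with models $Z',Z$, and suppose that $\varphi:X\to Z$ is a morphism. Let $A$ be very ample on $Z$. Let $L$ be a nef Cartier divisor that is ample on a general fibre $V$ of $Z\dashrightarrow Z'$. Then there is $t>0$ such that*
$$\omega_K-\omega_{K'}+t\varphi^*(L+\eta A)$$
*is $\mathbb Q$-linearly equivalent to an effective divisor for every rational $\eta>0$.*

*Proof.* Put $e=\dim V$, and choose an integer $a$ with $(aL-A)|_V$ ample. Let $M=ja(L+\eta A)$ with $j$ large and divisible. Then $(M-jA)|_V$ is globally generated, and $H^0(Z,M)\to H^0(V,M|_V)$ is onto. So there are $N=\binom{j+e}{e}$ sections $s_1,\dots,s_N$ of $M$ that give a basis of the $j$-jets on $V$ at a general point.

Outside a subset of codimension two in $X$, there are local analytic coordinates $(w,z,x)$ with $\Omega_{K'}=\langle dw\rangle$ and $\Omega_K=\langle dw,dz\rangle$. In a local trivialization of $M$, the $\varphi^*s_i$ are holomorphic functions of $(w,z)$. Consider the Wronskian
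$$\det\big(\partial_z^\alpha\varphi^*s_i\big)_{|\alpha|\le j,\ 1\le i\le N}.$$
It is a nonzero section of the determinant of the bundle of $j$-jets in the $z$-directions. That bundle has graded pieces $\varphi^*M\otimes\operatorname{Sym}^l(\Omega_K/\Omega_{K'})$ for $0\le l\le j$. Hence
$$N\varphi^*M+\frac{Nj}{e+1}(\omega_K-\omega_{K'})$$
is effective. Take $t=(e+1)a$. ∎

### Proof of Theorem 3.1

We prove, for all $(X,f)$ and all invariant $K$, that every component of $R_K$ is expanding. The theorem is the case $K=\mathbb C(X)$. We use induction on the transcendence degree of $K$.

Let $(Z,g)$ be a model of $K$, with a very ample divisor $A$. Replacing $X$ by the normalized graph, we may assume that $\varphi:X\to Z$ is a morphism. We may also assume that $R_K\ne0$.

Let $\mathcal S$ consist of the components of $f^{j*}R_K$ for $j\ge0$. If $K_{\mathcal S}\ne K$, we conclude by induction, Lemma 3.3(1) and (E3). So assume that $K_{\mathcal S}=K$.

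**Step 1: rational curves of maximal growth.** Put $a_k=\sum_{j<k}\deg f^{j*}R_K$. Then $a_k\ge k$. By Lemma 3.3(2), the class $c\sum_{j<s}f^{j*}R_K-\varphi^*A$ is effective for some $c$ and $s$. Pull this back by $f^{k-s}$. The functional $\deg\varphi^*(\cdot)$ is positive on nonzero nef classes, and $A$ is interior to the invariant nef cone. So for large $k$,
$$\max\big(k,\|g^{k*}\|\big)\le c\,a_k, \tag{2}$$
where $\|g^{k*}\|$ is an operator norm on $N^1(Z)$.

Let $\widetilde Z\to Z$ be a resolution, and let $C\subset X$ be a general complete intersection curve for $H$. Let $h:C\to\widetilde Z$ lift $\varphi f^k|_C$. Pulling back top forms and using Lemma 3.2, we get
$$\deg h^*(-K_{\widetilde Z})\ge-\deg f^{k*}\omega_K=a_k-\deg\omega_K .$$
The nef class $A_k=(g^*)^{-k}A$ has constant degree $\deg\varphi^*A$ on $h$.

The Miyaoka–Mori theorem [Ko, II.5.8] gives, through each point of $h(C)$, a rational curve of $A_k$-degree at most $2\dim Z\cdot\deg h^*A_k/\deg h^*(-K_{\widetilde Z})$. So through a fixed very general point of $Z$ there is, for every large $k$, a rational curve $\ell_k$ with
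$$\|g_*^{-k}\ell_k\|\le c/a_k. \tag{3}$$
By (2), the integral classes $\ell_k$ are bounded. One class $\ell$ therefore occurs for infinitely many $k$.

Let $q$ be the spectral radius of $g^*$. By the Jordan decomposition,
$$\|g^{k*}\|\asymp k^bq^k,\qquad \|g_*^{-k}\ell\|\asymp k^{b'}\mu^{-k},$$
with $b,b'\ge0$ and $0<\mu\le q$. Inequalities (2) and (3) force $\mu=q>1$ and $b=b'=0$. Thus the positive powers of $g^*/q$ are bounded, and $\ell$ lies in
$$P=\{\beta\in N_1(Z):\ \|g_*^{-k}\beta\|=O(q^{-k})\}.$$
On $P$, the map $g_*/q$ is semisimple with eigenvalues of modulus one. If an effective cycle has class in $P$, then so do its components.

The classes $g_*^k\ell$ span a rational subspace of $P$, say of dimension $m$. The determinant of $g_*$ on it shows that $q^m$ is an integer.

**Step 2: a smaller invariant field.** Put $T=g^{m*}/q^m$ and
$$L=\lim_{N\to\infty}\frac1N\sum_{k<N}T^kA .$$
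This is the projection of $A$ to $\ker(T-1)$ along $\operatorname{im}(T-1)$. So $L$ is rational and nef, and $g^{m*}L\equiv q^mL$. All positive and negative powers of $g_*/q$ are bounded on $P$. Hence $L\cdot\beta\ge c^{-1}A\cdot\beta$ for effective $\beta\in P$. Rescale $L$ to be Cartier.

For each $N$, consider the proper family of connected effective 1-cycles on $Z$ with rational components, class in $P$, and degree at most $N$. By the theorem of Campana and Kollár–Miyaoka–Mori [Ko, IV.4.16], there is an almost holomorphic fibration whose general fibres are the equivalence classes generated by this family.

These fibrations stabilize, for $N\gg0$, to a fibration $Z\dashrightarrow Z'$. Its general fibre $V$ has positive dimension by Step 1. The map $g$ sends rational curves with class in $P$ to curves of the same kind. So $K'=\mathbb C(Z')$ is invariant, and $K'\subsetneq K$.

By [Ko, IV.3.13.3], every curve in $V$ is numerically a rational combination of components of the connecting cycles. Its class thus lies in $P$. Hence $(L-c^{-1}A)|_V$ is nef, and $L|_V$ is ample.

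The components of $R_{K'}$ are expanding by induction. It remains to treat the effective divisor
$$R'=R_K-R_{K'}\sim\omega-f^*\omega,\qquad\text{where }\omega=\omega_K-\omega_{K'} .$$

**Step 3: the remaining ramification.** Write $L$ also for its pullbacks, and let $\nu$ be maximal with $L^\nu$ nonzero. If $\nu=n$, then $L$ is big on $X$, so a multiple of $L$ dominates any given divisor. Since $\delta^{-mk}f_*^{mk}L\equiv q^{-mk}L$, every prime divisor is then expanding.

Assume that $\nu<n$, and put $\gamma=L^\nu H^{n-\nu-1}$, so that $L\cdot\gamma=0$. For $k$ divisible by $m$, pull back the divisor of Lemma 3.5 by $f^k$, intersect with $\gamma$, and let $\eta\to0$. This gives
$$0\le f^{k*}\omega\cdot\gamma=\omega\cdot\gamma-\sum_{j<k}f^{j*}R'\cdot\gamma .$$
The summands are nonnegative integers, so they vanish for all $j\ge j_0$, for some $j_0$.

Let $\mathcal S'$ consist of the components of $f^{j*}R'$ for $j\ge j_0$, and put $K''=K_{\mathcal S'}$. By Lemma 3.3(2), every $K''$-vertical divisor has intersection zero with $\gamma$.

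We claim that every $K''$-vertical prime divisor is expanding. We may assume that $K''\neq\mathbb C$. Let $(Z'',g'')$ be a model, and let $p:X''\to X$ and $\psi:X''\to Z''$ be the projections from the normalized graph. The projection formula gives
$$\psi^*\theta\cdot L^\nu\cdot(p^*H)^{n-\nu-1}=0$$
for every effective Cartier divisor $\theta$ on $Z''$, hence for all $\theta\in N^1(Z'')$.

By Perron–Frobenius, applied to $(g''^*)^{-1}$, there is a nonzero nef eigenvector $\theta$ whose eigenvalue $\lambda$ is the least modulus of an eigenvalue of $g''^*$. Since $\psi^*\theta\cdot L^\nu$ is zero, Lemma 3.4 for $f^m$ on $X''$ forces $\lambda=q>1$. So $(g''^*)^{-k}\to0$. Every $K''$-vertical prime divisor on $X''$ is contained in the pullback of an effective Cartier divisor on $Z''$. The claim follows.

Finally, let $E$ be a component of $R'$, and let $E'$ be a component of $f^{j_0*}E$. If $E'$ is $K''$-vertical, then $E$ is expanding by the claim and (E1). Otherwise $E'$, and hence $E$, is totally periodic by Lemma 3.3(1), and (E3) applies. ∎

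## 4. Splitting off the automorphism

**Theorem 4.1.** *Let $f$ be an endomorphism of a simply connected smooth projective variety $X$. Then $(X,f)\cong(Y,f_Y)\times(F,f_F)$, where $f_Y$ is an automorphism, $F$ is rationally connected, and $f_F$ is int-amplified.*

*Proof.* Let $\pi:X\to Y$ be the fibration of Proposition 2.2. The base $Y$ is simply connected, so the étale map $f_Y$ is an automorphism. We may assume that the fibres have positive dimension.

Let $\mathcal S$ be the set of all expanding prime divisors. It is closed under preimages by (E1). Let $K=\mathbb C(X)_{\mathcal S}$, and let $D$ be the sum of the $K$-horizontal members of $\mathcal S$. By Lemma 3.3 and (E2), we have $f^{-1}(D)=D$, and every $K$-vertical prime divisor is expanding.

**Step 1: no expanding divisor contains a fibre.** Suppose that $E$ contains a fibre $F$. As $f_Y$ is an automorphism, a general point $x$ of the fibre $f^k(F)$ has $\delta^k$ preimages under $f^k$. They all lie in $F$, and $f^k$ is étale at each of them. Therefore
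$$\deg f^k_*E\ge\operatorname{mult}_xf^k_*E\ge\delta^k,$$
so $E$ is not expanding.

It follows that every $u\in K^*$ is a unit at the generic point of every fibre $F$. So restriction embeds $K$ in $\mathbb C(F)$.

**Step 2: local triviality.** Let $\mathcal G\subset T_X$ be the reflexive sheaf of vector fields that annihilate $K$ and are tangent to $D$. By Lemma 3.2(1), they are tangent to every expanding divisor.

We claim that $df:\mathcal G\to f^*\mathcal G$ is an isomorphism. It is enough to check this at the generic point of each component $E$ of $R_f$. By Theorem 3.1, $E$ is either $K$-vertical or a component of $D$. The first case is Lemma 3.2(2). In the second case, $df$ is an isomorphism on $T_X(-\log D)$ at that point, and $\mathcal G$ is saturated in this sheaf. This proves the claim.

Since $f_Y$ is étale, $\mathcal E=\ker(\mathcal G\to\pi^*T_Y)$ also satisfies $df:\mathcal E\cong f^*\mathcal E$.

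By Corollary 2.3, $\mathcal G$ and $\mathcal E$ are trivial on every fibre. So the locally free locus of $\mathcal G$ has the form $\pi^{-1}(Y^\circ)$, with $\operatorname{codim}(Y\setminus Y^\circ)\ge2$. In particular $Y^\circ$ is simply connected.

By Step 1, a transcendence basis of $K$ has independent differentials on each fibre $F$, and $F\not\subset D$. Hence $\mathcal G\to\pi^*T_Y$ is surjective at a general point of $F$. Both sheaves are trivial on $F$, so it is surjective along all of $F$.

Over $Y^\circ$, this surjection is therefore the pullback of a surjection of vector bundles. So vector fields on a small open set $U\subset Y^\circ$ lift to sections of $\mathcal G$ on $\pi^{-1}(U)$. After shrinking $U$, their flows give an isomorphism
$$\pi^{-1}(U)\cong U\times F .$$
Under it, the functions in $K$ depend only on the second coordinate, and every expanding prime divisor $E$ becomes $U\times E_F$.

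In particular $E_F=E|_F$ is reduced. The irreducible components of the fibres of $E$ form a covering space of $Y^\circ$. This covering is connected, because the smooth locus of $E$ over $Y^\circ$ is connected. As $Y^\circ$ is simply connected,
$$E|_F\text{ is a prime divisor for every expanding }E. \tag{4}$$

Fix a fibre $F$ over $Y^\circ$. By the local product structure, the trivial bundle $\mathcal E|_F$ is the sheaf of vector fields on $F$ that annihilate $K|_F$ and are tangent to $D|_F$. Let $G$ be the identity component of the group of automorphisms of $F$ that fix $K|_F$ pointwise and preserve $D|_F$. Its Lie algebra is $H^0(F,\mathcal E|_F)$. It is a linear algebraic group, because $H^1(F,\mathcal O_F)=0$. We will show that $G$ is trivial.

**Step 3: $G$ contains no additive subgroup.** Suppose that $v$ generates a subgroup $\mathbb G_a\subset G$. Let $b:\mathbb P^1\to F$ extend a nonconstant orbit map, and put $\beta=b_*[\mathbb P^1]$.

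We have $\mathcal E\cong f^{k*}\mathcal E$, and $\mathcal E$ is trivial on the fibre $F_k=f^k(F)$. So there is a vector field $v_k$ on $F_k$ with $df^k(v)=f^{k*}v_k$. The curve $f^kb$ is an integral curve of $v_k$.

As $H^1(F_k,\mathcal O)=0$, the field $v_k$ is linear in the embedding of $F_k$ by the complete system of $H|_{F_k}$. Thus
$$f^kb(t)=[\exp(tB_k)w_k]$$
for a matrix $B_k$ and a vector $w_k$. The size of $B_k$ is bounded by an integer $N$ independent of $k$.

Ratios of the coordinates are rational in $t$, so $w_k$ lies in a single generalized eigenspace of $B_k$. The curve is therefore given by polynomials of degree less than $N$. Hence $H\cdot f^k_*\beta<N$ for all $k$. There are only finitely many such effective classes, so $\beta$ is periodic. This contradicts Corollary 2.3(2).

A connected linear group without additive subgroups is a torus. So $G$ is a torus.

**Step 4: $G$ is trivial.** Otherwise there is $u\in\mathbb C(F)^*$ on which $G$ acts by a nontrivial character. For example, take a ratio of two weight vectors in $H^0(F,H|_F)$ with different weights.

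Each component $Q$ of $\operatorname{div}u$ is $G$-invariant, so $\mathcal E|_F$ is tangent to it. Either $Q\subset D|_F$, or $Q$ is $K|_F$-vertical by Lemma 3.2(1). In the second case $Q$ lies in the divisor of an element of $K^*$. In both cases $Q$ lies in an expanding prime divisor $E$, and (4) gives $Q=E|_F$.

Thus $\operatorname{div}u=\Delta|_F$ for an integral combination $\Delta$ of expanding divisors. The line bundle $\mathcal O(\Delta)$ is trivial on one fibre. It is then trivial on all fibres, since they are simply connected. So $\Delta\sim\pi^*M$ for a divisor $M$ on $Y$.

Now $(f^*)^{-k}\Delta\to0$, so $(f_Y^*)^{-k}M\to0$. These classes are integral because $f_Y$ is an automorphism. Hence $M\equiv0$, and so $\Delta=\operatorname{div}\tilde u$ for some $\tilde u\in\mathbb C(X)^*$. By definition $\tilde u\in K$. But $\tilde u|_F$ is a constant multiple of $u$, which is not $G$-invariant. This is a contradiction.

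**Step 5: conclusion.** Since $G$ is trivial, the torsion-free sheaf $\mathcal E$ is zero. So $\mathcal G\to\pi^*T_Y$ is an isomorphism, and $\mathcal G=\mathcal F_K$ is an integrable complement to $T_{X/Y}$.

As $\pi$ is proper and $Y$ is simply connected, Ehresmann's theorem gives $X\cong Y\times F$, with $\mathcal G$ tangent to the first factor. This isomorphism is algebraic by GAGA. The map $f$ preserves both foliations, so $f=f_Y\times f_F$.

We have $K=\mathbb C(F)$. The pullback of an effective ample divisor $A$ on $F$ is $K$-vertical, so its components are expanding. Thus $(f_F^*)^{-k}A\to0$. As $A$ is interior to the invariant nef cone, all eigenvalues of $f_F^*$ have modulus greater than 1. ∎

## 5. Proofs of Theorem A and Corollary B

*Proof of Theorem A.* By Theorem 4.1, we may assume that $X$ is rationally connected and that $f$ is int-amplified. Then $X$ is of Fano type [Yo, Corollary 1.4]. So its nef cone has finitely many extremal rays, each generated by a base-point-free divisor.

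Choose $m$ such that $f^{m*}$ fixes every ray. Let $q_1,\dots,q_r$ be its distinct eigenvalues; they are integers greater than 1. Let $L_i$ be the sum of the chosen generators with eigenvalue $q_i$. Let $\varphi_i:X\to X_i$ be the morphism with connected fibres defined by $L_i$.

The map $f^*$ permutes the rays with eigenvalue $q_i$. So $L_i$ and $f^*L_i$ vanish on the same curves, and $f$ descends to an endomorphism $f_i$ of $X_i$. The iterate $f_i^m$ is $q_i$-polarized.

Since $\sum L_i$ is ample, the map $\varphi=(\varphi_i):X\to\prod X_i$ is finite. Lemma 3.4 gives $\sum\dim X_i\le\dim X$. So $\varphi$ is also surjective. If $r=1$, it has connected fibres and is an isomorphism. We now show that it is an isomorphism when $r>1$ too.

Put $K_i=\mathbb C(X_i)$. As $\varphi$ is finite and surjective, a prime divisor is $K_i$-vertical for at most one $i$. Hence $R_f\ge\sum R_{K_i}$. The map $\bigoplus\Omega_{K_i}\to\Omega^1_X$ is generically bijective. Let $\Theta\ge0$ be the divisor of its determinant. By Lemma 3.2,
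$$\Theta-f^*\Theta\sim R_f-\sum R_{K_i}\ge0 .$$
So $(f^*)^{-k}\Theta-\Theta$ is pseudo-effective for every $k\geq 0$. Letting $k\to\infty$ shows that $-\Theta$ is pseudo-effective, so $\Theta=0$. By reflexivity,
$$\Omega_X^1=\bigoplus_i\Omega_{K_i}.$$

For each $i$ we obtain a splitting $T_X=\mathcal F_{K_i}\oplus\bigcap_{j\ne i}\mathcal F_{K_j}$ into integrable subbundles. On a rationally connected manifold, such a splitting comes from a product $X=X_i'\times X_i''$ [Hö, Theorem 1.4].

The map $\varphi_i$ factors through a birational morphism $X_i''\to X_i$. This morphism is finite, because $\varphi$ is finite and the other $\varphi_j$ are constant on the slices $\{x\}\times X_i''$. So it is an isomorphism. Hence $X_i$ is smooth and $\Omega_{K_i}=\varphi_i^*\Omega_{X_i}^1$. Thus $\varphi$ is étale. Its target is rationally connected, hence simply connected, so $\varphi$ is an isomorphism.

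Finally, $(f_i^m)^*$ is diagonalizable with positive eigenvalues. They all have modulus $q_i$, because $f_i^m$ is polarized. So $(f_i^m)^*=q_i\cdot\mathrm{id}$. ∎

*Proof of Corollary B.* We have $N^1(X)=\bigoplus_{i\ge0}N^1(X_i)$. On $N^1(X_0)$, the eigenvalues are algebraic units with product $\pm1$. For $i\ge1$, the eigenvalues on $N^1(X_i)$ are $m$-th roots of $q_i$, so they are non-units of modulus $q_i^{1/m}$. Write $(T,f_T)=\prod_{i\ge1}(X_i,f_i)$.

(1) The hypothesis forces $X_0$ to be a point. Each $f_i^*$ has a scalar power and positive eigenvalues, so it is a scalar. This scalar is an integer, since $f_i^*$ preserves a lattice.

(2) The number $r$ is the number of polarized factors, so $r\le n$. A simply connected smooth projective curve is $\mathbb P^1$. If $r\ge n-1$, all factors of positive dimension are curves, except for at most one rational surface with a polarized endomorphism. Such a surface is toric [Na1, Theorem 3].

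(3) Let $\partial T$ be the sum of the prime divisors $Q\subset T$ with $X_0\times Q\subset D$. Then $f_T^{-1}(\partial T)=\partial T$. Since $R_f=X_0\times R_{f_T}$, the map $f_T$ is étale outside $\partial T$. So $(T,\partial T)$ is toric by [MZ, Theorem 1.5].

The other components $E$ of $D$ are permuted by $f$, and $f$ is unramified along them. So $f^{s*}E=E$ for some $s\ge1$. The class of $E$ then has no $N^1(T)$-component, and $E$ is pulled back from $X_0$.

(4) As $f_0$ is an automorphism, $f_T$ is Galois. A smooth rationally connected variety with an int-amplified Galois endomorphism is toric [JL].

(5) The conjecture says that the arithmetic degree of a point with Zariski dense orbit equals the spectral radius of $f^*|_{N^1(X)}$. The arithmetic degree never exceeds this radius.

The projections to the factors are given by semiample line bundles. Since $\operatorname{Pic}^0(X)=0$, they are defined over $\overline{\mathbb Q}$. The spectral radius is attained on some factor. Dense orbits project to dense orbits, and projection does not increase arithmetic degree. The conjecture is unchanged by iteration and holds for polarized maps [KS]. So only the factor $f_0$ remains. ∎
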